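# Hopf rigidity for Minkowski billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a totally integrable billiard in a normed plane is, in suitable coordinates, the Euclidean circular billiard. No symmetry is assumed, and the table and the unit ball need only be strictly convex with $C^1$ boundary. This answers a question of Ostrover. For $C^2$ boundaries of positive curvature we prove more: it suffices that one annulus foliated by invariant curves fills a fraction $1-\eta$ of the phase space, where $\eta>0$ is an absolute constant. The proofs treat a Minkowski billiard as the square of a symplectic billiard on two curves.

## 1. Introduction

Write $[u,v]=\det(u,v)$, and write $|K|$ for the area of $K$. Let $Q,P\subset\mathbb R^2$ be convex bodies with $0\in\operatorname{int}P$, and put
$$\|v\|=\max_{p\in P}\,[p,v].$$
Every norm on the plane, symmetric or not, has this form. Call $(Q,P)$ *admissible* if both bodies are strictly convex with $C^1$ boundary. Call it *regular* if both boundaries are $C^2$ with positive curvature.

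Parametrize $\partial Q$ counterclockwise by $\gamma:\mathbb R/\mathbb Z\to\partial Q$. The phase cylinder and the generating function are
$$\mathbb A=\{(x,x'):0<x'-x<1\}/\mathbb Z,\qquad L(x,x')=\|\gamma(x')-\gamma(x)\|.$$
For an admissible pair, the *Minkowski billiard map* [GT] is $T(x,x')=(x',x'')$, where $\partial_2L(x,x')+\partial_1L(x',x'')=0$. It preserves a natural area $\mu$ (Lemma 1).

An *invariant curve* is a $T$-invariant graph $x'=F(x)$, where $F$ lifts an orientation-preserving circle homeomorphism. For regular pairs, every non-contractible invariant simple closed curve has this form, by Birkhoff's theorem. A *band* is the union of a continuous, strictly increasing family of invariant curves $F_s$, with $s$ in an open interval.

The billiard is *totally integrable* if $\mathbb A$ is partitioned into invariant curves. Then $\mathbb A$ is a band, because $F(0)\mapsto F(x)$ is an increasing bijection between intervals for each $x$.

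Call $(Q,P)$ *round* if $Q$ and $P$ are homothetic ellipses. In suitable coordinates $Q$ is then a disc and $\|v\|=|v|+[c,v]$ with $|c|<1$. The linear term does not affect the dynamics, so $T$ is the ordinary circular billiard.

### The problem and previous results

Which Minkowski billiards are totally integrable? The following special case is Question 2 in Bialy's section of the 2026 problem list [OP], where it is credited to Ostrover.

> Suppose that the Minkowski billiard of a norm, played in the unit ball of that norm, is totally integrable. Must the norm be Euclidean?

The best previous results known to us are these.

* Bialy [B] proved that totally integrable Euclidean billiards are circular. Wojtkowski [W] gave another proof.
* Bialy and Tsodikovich [BT] answered Ostrover's question under a rotational symmetry assumption.
* Baracco and Bernardi [BB] proved that totally integrable symplectic billiards are ellipses, for $C^2$ tables of positive curvature. For centrally symmetric tables, half of the phase space suffices if it is bounded by a curve of 4-periodic orbits [BBN]. Tsodikovich [Ts] proved local rigidity for rationally integrable smooth perturbations of ellipses.

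For the Euclidean norm, much is known about integrability near the boundary [ADK, KS, BM, K], and a proof of the near-boundary Birkhoff conjecture has been announced [O]. We do not use these results. In our problem both the table and the norm are unknown.

### New results

**Theorem A.** *The billiard of an admissible pair is totally integrable if and only if the pair is round.*

**Corollary.** *Ostrover's question has an affirmative answer, for symmetric and non-symmetric norms.*

*Proof.* By Theorem A we may assume that $Q$ is a disc and $\|v\|=|v|+[c,v]$. The unit ball of this norm is an ellipse of eccentricity $|c|$. It equals $Q$, so $c=0$. ∎

The next theorem requires neither total integrability, nor symmetry, nor closeness to an ellipse. It assumes nothing about the dynamics near the boundary.

**Theorem B.** *There is an absolute constant $\eta>0$ such that a regular pair is round whenever its billiard has a band that*

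*(a) contains curves of all rotation numbers in $[\eta,1-\eta]$, or*

*(b) has area at least $(1-\eta)\mu(\mathbb A)$.*

The constant comes from a compactness argument and is not explicit. The proof uses a local theorem that needs no bounds on curvature or higher derivatives.

**Theorem C.** *Every round pair has a neighbourhood in the Hausdorff metric with the following property. A regular pair in this neighbourhood is round if it has a band containing curves of all rotation numbers in $[1/4,2/3]$.*

The main tool is a sharp inequality. For arbitrary convex bodies and $0\le\rho\le1$, define
$$\ell(\rho)=\sup_\nu\int L\,d\nu .$$
Here $\nu$ ranges over probability measures on the closed cylinder $\overline{\mathbb A}$ whose two marginals on $\mathbb R/\mathbb Z$ agree and which satisfy $\int(x'-x)\,d\nu=\rho$. Thus $-\ell$ is Mather's $\beta$-function.

**Theorem D.** *For all planar convex bodies $Q,P$ and all $\rho\in(0,1)$,*
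$$\ell(\rho)\ \ge\ \frac2\pi\sqrt{|Q|\,|P|}\;\sin\pi\rho .$$
*Equality holds for one such $\rho$ if and only if the pair is round.*

The case $P=Q$ corresponds to the inequality of Sas [Sa] and its extension by Baranzini, Bialy and Sorrentino [BBS], who also treat the Euclidean norm. The limit $\rho\to0$ is Minkowski's mixed area inequality. For $\rho=1/2$, with $Q$ the unit ball of a symmetric norm, it is the planar Blaschke–Santaló inequality.

### Method

Albers, Chavez Caliz and Tabachnikov [ACT] identify a symplectic vector space with its dual and observe that, for $P=Q$, the Minkowski billiard map is the square of the symplectic billiard map. We use their description for $P\neq Q$. An orbit becomes a chain $\dots,q_0,p_0,q_1,p_1,\dots$ alternating between $\partial Q$ and $\partial P$, with a bilinear action. We can then choose trial chains, and make variations, on the two curves independently.

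Taking $P=Q$ doubles rotation numbers, so our theorems also apply to symplectic billiards. Theorem A extends [BB] to strictly convex $C^1$ tables. Theorem B shows that a regular symplectic billiard with a band covering the rotation numbers $[\eta/2,(1-\eta)/2]$ is an ellipse.

## 2. Preliminaries

### The interlaced chain

Put $n_\theta=(\cos\theta,\sin\theta)$ and $\tau_\theta=n_{\theta+\pi/2}$. Let $h_Q,h_P$ be the support functions. For an admissible pair, let $q(\theta)\in\partial Q$ and $p(\phi)\in\partial P$ be the points with outer normals $n_\theta$ and $n_\phi$. Both parametrizations are homeomorphisms.

A chord from $q(\theta)$ to $q(\theta')$ has direction $\tau_\phi$, where $\phi-\theta$ and $\theta'-\phi$ lie in $(0,\pi)$. The maximum defining its norm is attained only at $p(\phi)$. If $\gamma$ has constant speed $v_0$, then $L$ is $C^1$ on $\mathbb A$ and
$$-\partial_1L=v_0\langle p(\phi),n_\theta\rangle,\qquad \partial_2L=v_0\langle p(\phi),n_{\theta'}\rangle. \tag{1}$$
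The first expression is strictly decreasing in $x'$, and the second is strictly increasing in $x$. At a given point of $\partial Q$, the first over outgoing chords and the second over incoming chords have the same range. Hence $T$ is a homeomorphism.

An orbit is therefore a sequence $\dots<\theta_0<\phi_0<\theta_1<\phi_1<\dots$ with all gaps in $(0,\pi)$, such that $q_i=q(\theta_i)$ and $p_i=p(\phi_i)$ satisfy
$$\langle p_i-p_{i-1},n_{\theta_i}\rangle=0,\qquad \langle q_{i+1}-q_i,n_{\phi_i}\rangle=0. \tag{2}$$
This is the symplectic billiard law, applied alternately on the two curves. For arbitrary points $q_i\in\partial Q$ and $p_i\in\partial P$,
$$\mathcal A:=\sum_i[p_i,\,q_{i+1}-q_i]\ \le\ \sum_i\|q_{i+1}-q_i\|, \tag{3}$$
with equality on orbits.

By (2), the dynamics is unchanged if we translate or dilate either body, or apply one element of $SL_2(\mathbb R)$ to both. These operations also preserve roundness.

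Let $M_+$ and $M_-$ be the $\|\cdot\|$-lengths of $\partial Q$ traversed counterclockwise and clockwise. Put $M=M_++M_-$.

**Lemma 1.** *Describe a chord by $p(\phi)$ and one of its endpoints $q(\theta)$, and let $s_Q,s_P$ be Euclidean arc lengths. The measure*
$$d\mu=|\sin(\phi-\theta)|\,ds_Q\,ds_P$$
*does not depend on which endpoint is used, and it is $T$-invariant. Moreover $\mu(\mathbb A)=M$ and*
$$\int_{\mathbb A}L\,d\mu=2|Q|\,|P|. \tag{4}$$

*Proof.* By (1), the two measures are the pullbacks of Lebesgue measure under $(x,-\partial_1L)$ and $(x',\partial_2L)$. Both give a rectangle $[x_0,x_1]\times[x_0',x_1']\subset\mathbb A$ the mass
$$L(x_1,x_1')-L(x_0,x_1')-L(x_1,x_0')+L(x_0,x_0').$$
So they coincide, and invariance follows from the definition of $T$. The total mass is $\int(h_P(\theta)+h_P(\theta+\pi))\,ds_Q=M$.

A chord of direction $\tau_\phi$ has norm $h_P(\phi)$ times its Euclidean length. For fixed $\phi$, integrating the Euclidean length against $|\sin(\phi-\theta)|\,ds_Q$ over initial points gives $|Q|$. Finally, $\int h_P\,ds_P=2|P|$. ∎

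### The function $\ell$

Here $Q,P$ may be arbitrary convex bodies. Reparametrizing $\partial Q$ changes $x'-x$ by a term $k(x')-k(x)$ with $k$ periodic. Translating $P$ changes $L$ by such a term. Neither affects $\ell$. Also, $\ell$ is $SL_2$-invariant and scales linearly under dilation of either body.

The function $\ell$ is nonnegative and concave. Parametrizing by $\|\cdot\|$-arc length in either direction and using the triangle inequality gives $\ell(\rho)\le M_+\rho$ and $\ell(\rho)\le M_-(1-\rho)$. Hence
$$\lambda:=-\ell''$$
is a positive measure on $(0,1)$ of mass at most $M$. Put $\ell_0(\rho)=2\sin\pi\rho$. Since $\ell$ and $\ell_0$ vanish at both ends, two integrations by parts give
$$\int\ell_0\,d\lambda=\pi^2\int_0^1\ell\,\ell_0\,d\rho. \tag{5}$$
For two unit discs, Jensen's inequality shows that $\ell=\ell_0$.

### Invariant curves

The next two lemmas are standard for smooth twist maps; see [Si]. We prove them for admissible pairs.

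**Lemma 2.** *Let $\Gamma=\{x'=F(x)\}$ be an invariant curve of rotation number $\rho$, and put $c=-\int_0^1\partial_1L(x,F(x))\,dx$.*

1. *Each orbit segment in $\Gamma$ maximizes $\sum L(x_i,x_{i+1})$ among configurations with the same number of steps and the same lifted endpoints.*
2. *The average of $L$ along each orbit in $\Gamma$ is $\ell(\rho)$, and $c$ is a supergradient of $\ell$ at $\rho$.*
3. *Every invariant curve of rotation number $\rho$ meets $\Gamma$.*

*Proof.* Let $U'(x)=-\partial_1L(x,F(x))$ and $G(x,x')=L(x,x')-U(x')+U(x)$. By invariance,
$$\partial_2G(x,x')=\partial_2L(x,x')-\partial_2L(F^{-1}(x'),x').$$
This has the sign of $F(x)-x'$. So $G(x,\cdot)$ has its unique maximum at $F(x)$; call the value $g(x)$. For $\bar x$ near $x$,
$$G(\bar x,F(x))-G(x,F(x))\le g(\bar x)-g(x)\le G(\bar x,F(\bar x))-G(x,F(\bar x)).$$
Both bounds are $o(|\bar x-x|)$, because $\partial_1G$ is continuous and vanishes on $\Gamma$. Thus $g$ is a constant $\alpha$. With the periodic function $u(x)=U(x)-cx$, we obtain
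$$L(x,x')\le\alpha+c\,(x'-x)+u(x')-u(x), \tag{6}$$
with equality exactly on $\Gamma$.

Summing (6) proves (1). Integrating it gives $\ell(\sigma)\le\alpha+c\sigma$ for all $\sigma$. An invariant probability measure on $\Gamma$ gives equality at $\sigma=\rho$, and (2) follows. By (2), an invariant probability measure on any invariant curve of rotation number $\rho$ has $\int L=\alpha+c\rho$. By (6) it is supported on $\Gamma$, which proves (3). ∎

**Lemma 3.** *The curves of a band $\mathcal B$ are continuously parametrized by their rotation numbers, which fill an open interval $I$. We have*
$$\mu(\mathcal B)=\lambda(I),\qquad \int_{\mathcal B}L\,d\mu=\int_I\ell\,d\lambda. \tag{7}$$
*If $j/m\in I$, not necessarily in lowest terms, then $F_{j/m}^m(x)=x+j$ for all $x$.*

*Proof.* The rotation number is continuous and nondecreasing along the band. It is strictly increasing by Lemma 2(3). The supergradient $c(\rho)$ is continuous, so $\ell'=c$ on $I$.

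The area between the curves with rotation numbers $\rho_1<\rho_2$ is $c(\rho_1)-c(\rho_2)$. Thus the rotation number pushes $\mu|_{\mathcal B}$ forward to $\lambda|_I$. By invariance of $\mu$ and bounded convergence, we may replace $L$ in the integral by its time average $\ell(\rho)$. This proves (7).

Finally, $F_\rho^m(x)>x+j$ for all $x$ when $\rho>j/m$, and the reverse inequality holds when $\rho<j/m$. Let $\rho\to j/m$. ∎

## 3. Proof of Theorem D

Rotate so that neither boundary contains a vertical segment. This excludes only countably many directions. Translate so that the projections of $Q$ and $P$ to the horizontal axis are $[-a,a]$ and $[-b,b]$. In this section only, use Sas's counterclockwise parametrization [Sa] on both curves:
$$q(t)=(a\cos t,\,u(t)),\qquad p(t)=(b\cos t,\,v(t)).$$
The functions $u,v$ are continuous, piecewise monotone, and locally Lipschitz off $\pi\mathbb Z$. Hence they are absolutely continuous. With all integrals taken over $[0,2\pi]$,
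$$|Q|=a\int u\sin t\,dt,\qquad |P|=b\int v\sin t\,dt.$$

Put $\delta=\pi\rho$ and $\Delta k(t)=k(t+\delta)-k(t-\delta)$. The uniform measure on the chords from $q(t-\delta)$ to $q(t+\delta)$ is allowed in the definition of $\ell(\rho)$. Therefore
$$\ell(\rho)\ \ge\ \frac1{2\pi}\int\|\Delta q\|\,dt\ \ge\ \frac1{2\pi}\int[p,\Delta q]\,dt=:J. \tag{8}$$
We have $[p,\Delta q]=b\cos t\,\Delta u+2a\,v\sin t\sin\delta$, and $\int\cos t\,\Delta u\,dt=2\sin\delta\int u\sin t\,dt$. Hence
$$J=\frac{\sin\delta}{\pi}\Big(\frac ba|Q|+\frac ab|P|\Big)\ \ge\ \frac2\pi\sqrt{|Q||P|}\,\sin\delta .$$
This proves the inequality. Round pairs give equality, since two unit discs do.

Now suppose that equality holds, so that $\ell(\rho)=J$. By (8), $p(t)$ maximizes $[\,\cdot\,,\Delta q(t)]$ on $P$ for every $t$. Thus $[p',\Delta q]=0$ almost everywhere, that is,
$$b\,\Delta u=2a\sin\delta\;v'. \tag{9}$$

Next replace $q(t)$ by $q_s(t)=q(t+s\psi(t))$, where $\psi$ is smooth, periodic and vanishes near $\pi\mathbb Z$. For small $s$ this is another parametrization of $\partial Q$. So
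$$\frac1{2\pi}\int[q_s,\Delta p]\,dt=\frac1{2\pi}\int[p,\Delta q_s]\,dt\le\ell(\rho),$$
with equality at $s=0$. Since $q$ is Lipschitz near the support of $\psi$, we may differentiate at $s=0$. As $\psi$ is arbitrary, $[q',\Delta p]=0$ almost everywhere, that is,
$$a\,\Delta v=2b\sin\delta\;u'. \tag{10}$$

Let $U_m,V_m$ be the Fourier coefficients of $bu$ and $av$. Equations (9) and (10) become
$$\sin(m\delta)\,U_m=m\sin\delta\;V_m,\qquad \sin(m\delta)\,V_m=m\sin\delta\;U_m .$$
For $|m|\ge2$ we have $|\sin m\delta|<|m|\sin\delta$, so $U_m=V_m=0$. Also $U_{\pm1}=V_{\pm1}$. Hence $q$ traces an ellipse and $bq-ap$ is constant. The pair is round. ∎

## 4. Proof of Theorem A

Round pairs are totally integrable. Conversely, suppose that $\mathbb A$ is a band. By Dini's theorem its curves tend uniformly to $x'=x$ and $x'=x+1$ at the two ends, so $I=(0,1)$.

Dilate so that $|Q|=|P|=\pi$. Theorem D then says that $\ell\ge\ell_0$. By (4), (7) and (5),
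$$2\pi^2=\int_{\mathbb A}L\,d\mu=\int\ell\,d\lambda\ \ge\ \int\ell_0\,d\lambda=\pi^2\int_0^1\ell\,\ell_0\ \ge\ \pi^2\int_0^1\ell_0^2=2\pi^2 .$$
Therefore $\ell=\ell_0$, and the pair is round by Theorem D. ∎

## 5. Proof of Theorem C

Suppose that a sequence of non-round regular pairs $(Q_n,P_n)$ converges to a round pair, and that each has a band with $I\supset[1/4,2/3]$. We will extract a nonzero limiting perturbation and then show that it vanishes.

### Step 1. Normalization

We may assume that the limit consists of two unit discs. Apply to both bodies a positive symmetric matrix $S_n\in SL_2(\mathbb R)$ that minimizes the Euclidean perimeter of $S_nQ_n$. Since $Q_n$ tends to the disc, $S_n$ tends to the identity.

Drop the index $n$ for now. Let $r_Q=h_Q+h_Q''$ and $r_P=h_P+h_P''$ be the radii of curvature. Minimality gives $\int\langle S\tau_\theta,\tau_\theta\rangle\,r_Q\,d\theta=0$ for every traceless symmetric $S$. So the second Fourier coefficient of $h_Q$ vanishes. After separate dilations and translations tending to the identity, we have $h_Q=1+f$ and $h_P=1+g$, with
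$$\hat f_0=\hat f_1=\hat f_2=0,\qquad \hat g_0=\hat g_1=0. \tag{11}$$
Put
$$\varepsilon=\|f\|_\infty+\|f'\|_\infty+\|g\|_\infty+\|g'\|_\infty .$$
Then $\varepsilon>0$, because the pair is not round. Hausdorff convergence to a disc implies that $q(\theta)=(1+f)n_\theta+f'\tau_\theta$ tends uniformly to $n_\theta$, and likewise for $p$. Hence $\varepsilon\to0$. Unless stated otherwise, constants in $O(\cdot)$ do not depend on the pair.

Write $t=\phi-\theta$, and define on the torus of pairs $(\theta,\phi)$
$$y=\langle p(\phi),n_\theta\rangle=(1+g(\phi))\cos t-g'(\phi)\sin t,$$
$$z=\langle q(\theta),n_\phi\rangle=(1+f(\theta))\cos t+f'(\theta)\sin t.$$
The reflection law (2) reads
$$y(\theta_i,\phi_{i-1})=y(\theta_i,\phi_i),\qquad z(\theta_i,\phi_i)=z(\theta_{i+1},\phi_i). \tag{12}$$

### Step 2. Locating the invariant curves

By (12), the cosines of consecutive gaps in $\theta_0<\phi_0<\theta_1<\cdots$ differ by at most $2\varepsilon$. So the gaps themselves differ by $O(\varepsilon^{1/2})$. On an invariant curve of rotation number $\rho$ we have $|\theta_k-\theta_0-2\pi k\rho|<2\pi$. Hence
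$$|\phi_0-\theta_0-\pi\rho|\le\pi/k+O(k\varepsilon^{1/2}).$$
Taking $k=\lceil\varepsilon^{-1/4}\rceil$ shows that, on this curve,
$$\text{every gap equals }\pi\rho+O(\varepsilon^{1/4}). \tag{13}$$

Fix a smooth function $\chi\ge0$, not identically zero, supported in $[-1/4,1/4]$. Suppose that $\chi(y)$ or $\chi(z)$ is nonzero at either end of a chord. Then both gaps of that chord have cosine at most $1/4+O(\varepsilon)$ in absolute value. For small $\varepsilon$, (13) places the chord between the curves of rotation numbers $1/4$ and $2/3$. In particular, it lies in the band.

### Step 3. A localized Hopf inequality

Averaging a second variation is Hopf's method, introduced for billiards in [B]. The interlaced chain lets us confine the variation to the band.

Move $q(\theta)$ along $\partial Q$ with constant arc-length speed $\alpha=r_Q(\theta)\chi(y)$. Move $p(\phi)$ along $\partial P$ with constant speed $\beta=r_P(\phi)\chi(z)$. The second derivative of $[q,p]$ at the initial position is
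$$E(\theta,\phi)=2\alpha\beta\sin t-\frac{\alpha^2}{r_Q}[n_\theta,p]-\frac{\beta^2}{r_P}[q,n_\phi].$$
By (12), each vertex of an orbit receives the same speed from its two neighbours. So these speeds define a variation of the whole chain. A chord $(\theta,\phi,\theta')$ contributes
$$e=E(\theta,\phi)-E(\theta',\phi)$$
to the second variation of $\mathcal A$.

Take an orbit segment of $k$ chords in the band, and apply this variation while holding $q_0$ and $q_k$ fixed. By (3) and Lemma 2(1), the second variation is nonpositive. Fixing the endpoints changes only the two end terms, so
$$\sum_{i=0}^{k-1}e\circ T^i\le C .$$
Here $C$ may depend on the pair, but not on $k$ or the orbit. Integrate over the band, divide by $k$ and let $k\to\infty$. Since $e$ vanishes outside the band by Step 2, we get $\int_{\mathbb A}e\,d\mu\le0$.

The coordinates $(\theta,\phi)$ and $(\theta',\phi)$ identify $\mathbb A$ with the halves $\{\sin t>0\}$ and $\{\sin t<0\}$ of the torus. By Lemma 1, $\int e\,d\mu=\iint E\,r_Qr_P\sin t\,d\theta\,d\phi$, taken over the whole torus. Thus
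$$\iint\big(2A\,r_Q^2r_P^2-B_1\,r_Q^2r_P-B_2\,r_Qr_P^2\big)\,d\theta\,d\phi\le0, \tag{14}$$
where
$$A=\chi(y)\chi(z)\sin^2t,\qquad B_1=\chi(y)^2[n_\theta,p]\sin t,\qquad B_2=\chi(z)^2[q,n_\phi]\sin t .$$

### Step 4. A reverse Poincaré inequality

Put
$$\xi(\theta)=r_Q-1=f+f'',\qquad \zeta(\phi)=r_P-1=g+g'',\qquad X^2=\|\xi\|_{L^2}^2+\|\zeta\|_{L^2}^2 .$$
We claim that
$$X=O(\varepsilon). \tag{15}$$

Both $\xi$ and $\zeta$ have mean zero and exceed $-1$. So their $L^1$ norms are at most $4\pi$.

The coefficients $A,B_1,B_2$ are fixed smooth functions of $t,f(\theta),f'(\theta),g(\phi),g'(\phi)$. When the last four arguments vanish, each equals
$$w(t)=\chi(\cos t)^2\sin^2t .$$
Let $W=\int_0^{2\pi}w>0$. If $R(\theta,\phi)=\kappa\,w(t)+O(\varepsilon)$ with $\kappa$ a fixed number, then uniformly in $\theta$,
$$\int R\,\zeta\,d\phi=\kappa\int(w+w'')\,g\,d\phi+O(\varepsilon\|\zeta\|_{L^1})=O(\varepsilon). \tag{16}$$
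Likewise $\int R\,\xi\,d\theta=O(\varepsilon)$ uniformly in $\phi$.

Substitute $r_Q=1+\xi$ and $r_P=1+\zeta$ in (14) and expand.

| Monomials | Coefficients | Total contribution |
|---|---|---|
| $1$ | $2A-B_1-B_2$ | $O(\varepsilon^2)$ |
| $\xi,\ \zeta$ | $4A-2B_1-B_2,\ \ 4A-B_1-2B_2$ | $O(\varepsilon X)$ |
| $\xi\zeta$ | $8A-2B_1-2B_2$ | $O(\varepsilon X)$ |
| $\xi^2,\ \zeta^2$ | $2A-B_1,\ \ 2A-B_2$ | $(W+O(\varepsilon))X^2$ |
| $\xi^2\zeta,\ \xi\zeta^2$ | $4A-B_1,\ \ 4A-B_2$ | $O(\varepsilon X^2)$ |
| $\xi^2\zeta^2$ | $2A$ | $\ge0$ |

For the first row, use Taylor's formula in $f,f',g,g'$. The constant term vanishes. The linear terms have coefficients depending only on $t$, so they integrate to zero by (11). In the second and fourth rows the coefficients are $w+O(\varepsilon)$; in the second we also use that $\xi,\zeta$ have mean zero. The third and fifth rows follow from (16). The last row holds because $A\ge0$.

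Therefore $(W-O(\varepsilon))X^2\le O(\varepsilon X+\varepsilon^2)$, which proves (15).

Restore the index $n$. By (15), the pairs $(f_n,g_n)/\varepsilon_n$ are bounded in the Sobolev space $H^2$ of the circle, which embeds compactly in $C^1$. A subsequence converges in $C^1$ to a pair $(f_*,g_*)$. This pair satisfies (11). It is nonzero, by the definition of $\varepsilon_n$.

### Step 5. The limit vanishes

Fix integers $j,m>0$ with $j/m\in[1/4,2/3]$, and put $\delta=\pi j/m$. Consider closed chains $Z=(\theta_i,\phi_i)$ with
$$0\le\theta_{i+1}-\theta_i\le2\pi,\qquad \theta_{i+m}=\theta_i+2\pi j,\qquad \phi_{i+m}=\phi_i+2\pi j .$$
Let $\mathcal A_n(Z)$ be the action (3) over one period for $(Q_n,P_n)$. Let $\mathcal A_\circ(Z)$ be the same action for two unit discs. By bilinearity and $C^1$ convergence,
$$\mathcal A_n=\mathcal A_\circ+\varepsilon_n\mathcal A_*+o(\varepsilon_n) \tag{17}$$
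uniformly in $Z$, where $\mathcal A_*$ is continuous.

The equally spaced chains $Z(\theta)$, given by $\theta_i=\theta+2i\delta$ and $\phi_i=\theta+(2i+1)\delta$, all maximize $\mathcal A_\circ$. The first variation of the action under displacements $\dot q_i,\dot p_i$ is
$$\sum_i\big([\dot q_i,p_i-p_{i-1}]+[\dot p_i,q_{i+1}-q_i]\big).$$
This gives
$$\mathcal A_*(Z(\theta))=2\sin\delta\sum_{i=0}^{m-1}\Big(f_*(\theta+2i\delta)+g_*\big(\theta+(2i+1)\delta\big)\Big). \tag{18}$$

By Lemma 3, for each $\theta$ the invariant curve of rotation number $j/m$ contains a closed chain $Z_n(\theta)$ starting at $\theta$. By (3) and Lemma 2(2), it maximizes $\mathcal A_n$. By (13), it converges to $Z(\theta)$. For any $\theta'$ we thus have
$$\mathcal A_n(Z_n(\theta))\ge\mathcal A_n(Z(\theta')),\qquad \mathcal A_\circ(Z_n(\theta))\le\mathcal A_\circ(Z(\theta')).$$
Subtract, divide by $\varepsilon_n$ and use (17). The result is $\mathcal A_*(Z(\theta))\ge\mathcal A_*(Z(\theta'))$. So (18) is constant in $\theta$, and its $m$-th Fourier coefficient vanishes:
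$$(\widehat{f_*})_m+(-1)^j(\widehat{g_*})_m=0. \tag{19}$$

For every $m\ge3$, the interval $[m/4,2m/3]$ contains two consecutive integers. For $m=3,4$ these are $1$ and $2$, and for $m\ge5$ the interval has length greater than $2$. Both signs therefore occur in (19), so both coefficients vanish. For $m=2$, take $j=1$ and use (11) to get $(\widehat{g_*})_2=(\widehat{f_*})_2=0$. The coefficients with $m=0,1$ vanish by (11).

Hence $f_*=g_*=0$, contradicting Step 4. ∎

## 6. Proof of Theorem B

Suppose that non-round regular pairs $(Q_n,P_n)$ satisfy (a) or (b) with constants $\eta_n\to0$. Let $I_n$ be the rotation interval of the band, and let $\ell_n,\lambda_n,M_n$ be as in Section 2.

Normalize so that $|Q_n|=|P_n|=\pi$. By John's theorem we may also assume that $Q_n$ contains the disc of radius $1/2$ about the origin and lies in the disc of radius $2$. Let $D_n$ be the Euclidean diameter of $P_n$. Since $\|v\|\le D_n|v|$, we have $M_n\le8\pi D_n$.

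In case (a), $\ell_0\le2\pi\eta_n$ outside $I_n$. In case (b), Lemmas 1 and 3 give $\lambda_n((0,1)\setminus I_n)\le\eta_nM_n$. In either case,
$$\int_{(0,1)\setminus I_n}\ell_0\,d\lambda_n\le2\pi\eta_nM_n\le16\pi^2\eta_nD_n .$$
On the other hand, Theorem D, (7) and (4) give
$$\int_{I_n}\ell_0\,d\lambda_n\le\int_{I_n}\ell_n\,d\lambda_n\le2\pi^2 .$$
Adding these and using (5), we obtain
$$\int_0^1\ell_n\,\ell_0\,d\rho\le2+16\,\eta_nD_n. \tag{20}$$

The body $Q_n$ has a chord $v$ of Euclidean length at least $1$ perpendicular to a diameter of $P_n$. Traversing it back and forth shows that
$$\ell_n(1/2)\ge\tfrac12\big(\|v\|+\|-v\|\big)\ge D_n/2 .$$
By concavity, $\ell_n(\rho)\ge D_n\min(\rho,1-\rho)$. So the left side of (20) is at least $4D_n/\pi^2$, and therefore $D_n$ is bounded.

By Blaschke's selection theorem, a subsequence of the pairs converges to a pair $(Q,P)$ of convex bodies of area $\pi$. Translate so that $0\in\operatorname{int}P$. In radial parametrizations the generating functions converge uniformly. Hence $\ell_n$ converges uniformly to the function $\ell$ of $(Q,P)$.

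Now (20) gives $\int\ell\,\ell_0\le2=\int\ell_0^2$, while $\ell\ge\ell_0$. So $\ell=\ell_0$. Theorem D requires no regularity, and it shows that $(Q,P)$ is round.

It remains to check that $I_n\supset[1/4,2/3]$ for large $n$. This is clear in case (a). In case (b), $\lambda_n((0,1)\setminus I_n)\to0$, while $\lambda_n\to\pi^2\ell_0\,d\rho$ as distributions on $(0,1)$. So the interval $I_n$ eventually meets both $(0,1/4)$ and $(2/3,1)$, as required.

By Theorem C, $(Q_n,P_n)$ is round for large $n$. This contradiction completes the proof. ∎

## References

[ACT] P. Albers, A. Chavez Caliz, S. Tabachnikov, *Symplectic billiards as Minkowski billiards*, arXiv:2607.05986.

[ADK] A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).

[B] M. Bialy, *Convex billiards and a theorem by E. Hopf*, Math. Z. 214 (1993), 147–154.

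[BB] L. Baracco, O. Bernardi, *Totally integrable symplectic billiards are ellipses*, Adv. Math. 454 (2024).

[BBN] L. Baracco, O. Bernardi, A. Nardi, *Bialy–Mironov type rigidity for centrally symmetric symplectic billiards*, arXiv:2402.19154.

[BBS] S. Baranzini, M. Bialy, A. Sorrentino, *Isoperimetric-type inequalities for Mather's β-function of convex billiards*, arXiv:2509.06915.

[BM] M. Bialy, A. E. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022), 389–413.

[BT] M. Bialy, D. Tsodikovich, *Billiard tables with rotational symmetry*, Int. Math. Res. Not. (2023).

[GT] E. Gutkin, S. Tabachnikov, *Billiards in Finsler and Minkowski geometries*, J. Geom. Phys. 40 (2002), 277–301.

[K] I. Koval, *Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse*, arXiv:2111.12171.

[KS] V. Kaloshin, A. Sorrentino, *On the local Birkhoff conjecture for convex billiards*, Ann. of Math. 188 (2018).

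[O] OpenAI, *Continuous phase foliations create analytic caustic collars* and *Rigidity of smooth billiards with a continuous caustic collar*, preprints, September 2026, as cited in arXiv:2610.24848.

[OP] B. Albach et al., *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.

[Sa] E. Sas, *Über eine Extremumeigenschaft der Ellipsen*, Compositio Math. 6 (1939), 468–470.

[Si] K. F. Siburg, *The Principle of Least Action in Geometry and Dynamics*, Lecture Notes in Math. 1844, Springer, 2004.

[Ts] D. Tsodikovich, *Local rigidity for symplectic billiards*, arXiv:2501.08849.

[W] M. Wojtkowski, *Two applications of Jacobi fields to the billiard ball problem*, J. Differential Geom. 40 (1994), 155–164.
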